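\documentclass[11pt]{amsart}

\usepackage{hyperref}
\usepackage{amsfonts,amsmath,amsthm}
\usepackage{euscript}

\newcommand{\myF}{\EuScript F}
\newcommand{\myG}{\EuScript G}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}

\begin{document}

\title[Moments from matchings]{Moments from matchings\\
with applications to the hardness of counting paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
We reduce the computation of the first $O(n)$ moments of a dense form of
bounded degree in $n$ Boolean variables to counting perfect matchings in
hypergraphs with $O(n)$ vertices. For a bilinear form, bipartite graphs
suffice. As an application, we show that a subexponential-time algorithm for
counting Hamiltonian paths, or for the permanent of a $0/1$ matrix, would count
in subexponential time the satisfying assignments of every circuit with $O(n)$
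AND gates and \emph{any number} of XOR gates. In particular, it would decode
every binary linear code of length $n$ in subexponential time. The earlier
exponential lower bounds for these counting problems assume the Exponential
Time Hypothesis, whose refutation was announced in 2026. The bounds given here
need only the exponential hardness of decoding.
\end{abstract}

\maketitle

\section{Introduction}

Inclusion--exclusion turns a count of disjoint sets into a sum over the Boolean
cube. Many exact counting algorithms, from Ryser's formula~\cite{Ryse63} to the
trimmed transforms on the subset lattice~\cite{BHKK08}, work by evaluating such
a sum. The classical translation in the opposite direction, due to
Valiant~\cite{Vali79}, is far less economical. It spends a gadget on every
occurrence of a variable, so a dense quadratic form in $n$ variables already
takes of the order of $n^2$ vertices.

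This paper gives a translation whose size does not depend on the number of
monomials. Let $U$ be a set of $n$ elements, partitioned into classes
$U_1,\ldots,U_c$, and let $\myF$ be a family of $d$-subsets of $U$. For a tuple
$X=(X_1,\ldots,X_t)\in\myF^t$, let $\deg_X(v)$ be the number of indices $i$
with $v\in X_i$. Given a commutative ring $R$ and functions
$\varphi_1,\ldots,\varphi_c:\{0,1,\ldots,t\}\rightarrow R$, define the
\emph{degree sum}
\begin{equation}
\label{eq:degree-sum}
S=\sum_{X\in\myF^t}\ \prod_{a=1}^c\ \prod_{v\in U_a}
\varphi_a\bigl(\deg_X(v)\bigr).
\end{equation}

Our main examples of degree sums are the moments of the form
\[
P_\myF(x)=\sum_{Y\in\myF}\ \prod_{v\in Y}x_v .
\]
Let the variables of class $a$ range over a finite set $\Omega_a\subseteq\ZZ$,
with weights $w_a:\Omega_a\rightarrow R$. Expanding the $t$th power gives
\begin{equation}
\label{eq:moment}
\sum_x P_\myF(x)^t\prod_{a=1}^c\prod_{v\in U_a}w_a(x_v)=S
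\qquad\text{for}\qquad
\varphi_a(r)=\sum_{\omega\in\Omega_a}w_a(\omega)\,\omega^r,
\end{equation}
where $0^0=1$.

Write $H(x)=-x\log x-(1-x)\log(1-x)$, with natural logarithms. The notation
$O^*(\cdot)$ hides a polynomial in the size of the input, whose degree may
depend on the parameters that are held fixed. Our basic result is the following.

\begin{Thm}
\label{thm:reduction}
Fix $c\geq 1$, $d\geq 2$, and $K\geq 4$. There is a deterministic algorithm
that evaluates the degree sum \eqref{eq:degree-sum} with
\begin{equation}
\label{eq:reduction-time}
O^*\Bigl(\exp\bigl(H(2/K)\cdot(n+dt)\bigr)\Bigr)
\end{equation}
steps, ring operations, and calls to an oracle that counts the perfect
matchings of a $d$-uniform hypergraph with at most $dKn+dt$ vertices. If $d=2$
and $\myF$ is a bipartite graph with each class inside one side, then every
call is on a bipartite graph.
\end{Thm}

We use this result to study how fast paths can be counted. Bj\"orklund,
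Husfeldt, Kaski, and Koivisto~\cite{BHKK08} count the paths of length $\ell$ in
an $n$-vertex digraph in time $O^*(\exp(H(\ell/(2n))\cdot n))$. Their larger aim
was to get past the $2^n$ barrier for spanning paths. For the decision problem
much more is now available. Building on the recently announced refutations of
the Exponential Time Hypothesis (ETH)~\cite{Anth26,Open26}, Koana, Kumabe, and
Nederlof~\cite{KoKN26} decide Hamiltonicity in time $2^{o(n)}$. The same
refutations remove the hypothesis behind the exponential lower bounds for
counting~\cite{DHMTW14}. It is therefore natural to ask whether Hamiltonian
paths can also be counted in subexponential time. Curticapean~\cite{Curt26}
notes that, for dense permanents, an efficient reduction to the new algorithms
has not been ruled out.

We show that such an algorithm would make dense linear algebra over a small
field free of charge in exhaustive search. In an arithmetic circuit, a
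\emph{multiplication gate} has two operands, and a \emph{linear gate} computes
an arbitrary affine combination of earlier gates. Over $\FF_2$ these are AND
gates and XOR gates.

\begin{Thm}
\label{thm:paths}
For every prime $p$ there is a constant $\kappa$ with the following property.
Let $0<\delta\leq 1/100$, and suppose that the Hamiltonian paths between two
given vertices of a simple unweighted $N$-vertex digraph can be counted in time
$O^*(\exp(\delta N))$. Then, given an arithmetic circuit over $\FF_p$ with
\begin{itemize}
\item[(i)] $n$ inputs,
\item[(ii)] $m$ multiplication gates, and
\item[(iii)] any number of linear gates,
\end{itemize}
the inputs on which it evaluates to zero can be counted exactly in time
\begin{equation}
\label{eq:paths-time}
O^*\Bigl(\exp\bigl(\kappa\sqrt{\delta\log(1/\delta)}\cdot(n+m)\bigr)\Bigr).
\end{equation}
The reduction is deterministic. The conclusion also holds if the hypothesis is
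made instead for Hamiltonian paths in undirected graphs, for perfect matchings
in bipartite graphs, or for the chromatic polynomial.
\end{Thm}

Call a problem \emph{subexponential} in $n$ if it can be solved in time
$O^*(\exp(\delta n))$ for every $\delta>0$.

For example, take a linear code of length $n$ over a fixed finite field of
characteristic $p$, and fix a syndrome and a weight. Its at most $n$
independent parity checks are affine over $\FF_p$, and a test for zero costs
$O(1)$ multiplications. A Boolean circuit of size $O(n)$ combines the tests and
counts the nonzero symbols. Thus $m=O(n)$. Hence, if counting Hamiltonian paths
is subexponential, then so are the weight enumerator, the minimum distance, and
maximum-likelihood decoding, for \emph{every} linear code over that field.
Equivalently, if any one of these problems needs exponential time, then so does
counting Hamiltonian paths. By padding with isolated vertices, the same then
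holds for counting paths of length $\lfloor\alpha n\rfloor$, for every fixed
$0<\alpha<1$.

Theorem~\ref{thm:paths} also gives an obstacle that involves no conjecture.
Consider a class of Boolean functions that has polynomial-size descriptions and
is efficiently closed under negation and under substituting literals or
constants for variables. Ben-Sasson and Viola~\cite{BeVi14}, refining a method
of Williams~\cite{Will13}, prove the following. If the satisfiability of a
conjunction of three members on $n+O(\log n)$ inputs can be decided in
deterministic time $2^n/n^{\omega(1)}$, then some language in
$\mathrm{E}^{\mathrm{NP}}$ lies outside the class at infinitely many lengths.
Therefore deterministic subexponential counting of Hamiltonian paths would
give, for every constant $C$, a language in $\mathrm{E}^{\mathrm{NP}}$ that
infinitely often needs more than $Cn$ AND gates when XOR gates are free. We
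know of no explicit lower bound beyond $n-1$ in this model.

For perfect matchings, Theorem~\ref{thm:reduction} yields an equivalence.

\begin{Thm}
\label{thm:equivalence}
Fix $d\geq 2$. The following statements are equivalent.
\begin{itemize}
\item[(i)]
Counting the perfect matchings of an $n$-vertex $d$-uniform hypergraph is
subexponential.
\item[(ii)]
For every constant $C$, computing $\sum_{x\in\{0,1\}^U,\,|x|=k}P_\myF(x)^t$
from $\myF$, $k$, and $t\leq Cn$ is subexponential.
\end{itemize}
They imply that counting the solutions of $m$ equations of degree less than $d$
in $n$ variables over $\FF_2$ is subexponential in $n+m$.

For $d=2$ they are also equivalent to {\rm (i)} for bipartite graphs. In this
case they imply that, for every fixed $\eta>0$, approximating
$\max_{x,y\in\{\pm1\}^n}y^TAx$ within a factor $1+\eta$ is subexponential for
all $n\times n$ matrices $A$ with entries $\pm1$.
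\end{Thm}

Thus counting exact covers by $3$-sets is exponentially hard if solving $O(n)$
dense quadratic equations is. Deciding whether such a cover exists is now
subexponential~\cite{ChMZ26,KoKN26}.

\subsection{Further remarks and earlier work}

Theorem~\ref{thm:paths} has to overcome two separate losses. The first is in
degree. A dense linear system over $\FF_2$ is tested by the sign
$(-1)^{y^TAx}$, where the integer $y^TAx$ ranges over about $n^2$ values, so
interpolation asks for about $n^2$ moments. However, the sum we want has only
$O(n)$ bits, and the series $(-1)^s=\sum_r(-2)^r\binom{s}{r}$ converges
$2$-adically. Hence $O(n)$ moments determine the sum exactly. The second loss is
in size, and Theorem~\ref{thm:reduction} removes it. A term of the $t$th moment
involves only $t$ of the monomials, so most variables occur in it a bounded
number of times. We guess the exceptions and give every other variable a
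bounded number of copies.

Each ingredient has ancestors. Permanents with repeated rows and columns count
contingency tables; see Barvinok~\cite{Barv08}. The fillers of
\S\ref{sect:proof-reduction} adapt Tutte's gadget for degree-constrained
subgraphs~\cite{Tutt54}. Trading a subexponential number of queries for gadgets
of bounded size is the theme of Curticapean's block
interpolation~\cite{Curt18}, and his algorithm for the permanent~\cite{Curt26}
also separates small from large multiplicities. The truncated series is a
relative of the modulus-amplifying polynomials of Toda~\cite{Toda91} and of
Beigel and Tarui~\cite{BeTa94}, which were used for counting by Chan and
Williams~\cite{ChWi16} and by Williams~\cite{Will18}. Estimating a maximum from
a high moment is standard~\cite{Barv02}. What we add is the combination, which
keeps the number of vertices linear however dense the input is.

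Earlier work bearing on Theorems~\ref{thm:paths} and~\ref{thm:equivalence}
falls into three groups.

The first consists of algorithms. Koana and Kumabe~\cite{KoKu26} broke the
$2^n$ barrier for directed Hamiltonicity shortly before the subexponential
bound of~\cite{KoKN26}. The sparsification in~\cite{ChMZ26,KoKN26} keeps one
canonical solution and so does not preserve counts. Curticapean~\cite{Curt26}
computes the permanent with $O^*((2-10^{-40})^n)$ ring operations. The parity of
the number of directed Hamiltonian cycles can be computed in time
$O^*(1.619^n)$ by Bj\"orklund and Husfeldt~\cite{BjHu13}, and in time
$O^*(1.5^n)$ by Li~\cite{Li26}.

The second consists of conditional lower bounds. Dell, Husfeldt, Marx,
Taslaman, and Wahl\'en~\cite{DHMTW14} derive exponential lower bounds for the
permanent and the Tutte polynomial from ETH and its counting version. Their
permanent instances are sparse, and sparse permanents fall within the reach
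of~\cite{Anth26,Open26}. A surviving lower bound must therefore exploit
density. A sparse formula has $O(n)$ AND gates, so the hardness assumption
behind Theorem~\ref{thm:paths} is implied by the counting version of ETH. None
of our proofs depends on whether ETH is true.

The third concerns the problems from which we reduce. Decoding is
NP-hard~\cite{BeMT78}. The line of algorithms that starts with
Prange~\cite{Pran62} takes time $2^{\Theta(n)}$ even on random codes of
constant rate and relative error weight; see~\cite{BJMM12}. The worst-case
bounds for polynomial systems are likewise exponential~\cite{Dinu21,LPTWY17}.
The new satisfiability algorithms do not apply directly to these problems,
because a generic linear map needs $\Omega(n^2/\log n)$ gates of bounded fan-in.

We should be plain about what is not proved. We obtain neither a faster
algorithm for counting paths nor an unconditional lower bound. We do not know
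whether counting Hamiltonian paths reduces back to the problems of
Theorem~\ref{thm:equivalence} with linear size. Finally, our reductions divide
by factorials, so they say nothing about counting modulo a fixed prime.

\section{From degree sums to matchings}

\subsection{Preliminaries}

A \emph{perfect matching} of a hypergraph is a set of edges that partitions the
vertex set. All our graphs and hypergraphs are simple. We write $[\lambda^\tau]G$
for the coefficient of the monomial $\lambda^\tau$ in a polynomial $G$. We use
the standard estimate (see~\cite{Jukn01})
\begin{equation}
\label{eq:entropy}
\sum_{j\leq xN}\binom{N}{j}\leq\exp\bigl(H(x)\cdot N\bigr),
\qquad 0<x\leq 1/2 .
\end{equation}

Fix $c$, $d$, and $K$ as in Theorem~\ref{thm:reduction}. For $X\in\myF^t$, call
an element $v$ \emph{heavy} if $\deg_X(v)>K$, and \emph{light} otherwise. The
\emph{pattern} of $X$ is the pair $\pi=(J,(r_v)_{v\in J})$, where $J$ is the
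set of heavy elements and $r_v=\deg_X(v)$. A pair of this shape is
\emph{admissible} if $r_v>K$ for all $v\in J$ and $\sum_{v\in J}r_v\leq dt$.
The degrees in $X$ sum to $dt$, so every pattern is admissible.

\begin{Lem}
\label{lem:patterns}
There are at most $\exp(H(2/K)\cdot(n+dt))$ admissible pairs.
\end{Lem}
\begin{proof}
Admissibility implies $|J|\leq dt/K$. For $|J|=h$ there are $\binom{n}{h}$
choices of $J$, and there are $\binom{dt}{h}$ sequences of $h$ positive integers
with sum at most $dt$. We have $\binom{n}{h}\binom{dt}{h}\leq\binom{n+dt}{2h}$
and $2h\leq(2/K)(n+dt)$. Now sum over $h$ and apply \eqref{eq:entropy}.
\end{proof}

\subsection{Products of elementary symmetric polynomials}

Introduce indeterminates $\lambda_{a,s}$ for $1\leq a\leq c$ and
$1\leq s\leq K$. Let $e_{a,r}$ be the elementary symmetric polynomial of degree
$r$ in $\lambda_{a,1},\ldots,\lambda_{a,K}$, with $e_{a,0}=1$. A \emph{profile}
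is an array $\nu=(\nu_{a,r})$ of nonnegative integers, $1\leq a\leq c$ and
$1\leq r\leq K$, such that $\sum_r\nu_{a,r}\leq n$ for each $a$. Put
\[
E_\nu=\prod_{a=1}^c\prod_{r=1}^K e_{a,r}^{\,\nu_{a,r}} .
\]

The next lemma is the usual algorithm behind the fundamental theorem on
symmetric polynomials. We include the short proof.

\begin{Lem}
\label{lem:symmetric}
Given the coefficients of $G=\sum_\nu N_\nu E_\nu$, where $\nu$ ranges over the
profiles and $N_\nu\in\ZZ$, the integers $N_\nu$ can be computed in polynomial
time.
\end{Lem}
\begin{proof}
Order the monomials lexicographically, with
$\lambda_{a,1}>\cdots>\lambda_{a,K}$ for each $a$. The leading term of
$e_{a,r}$ is $\lambda_{a,1}\cdots\lambda_{a,r}$, so the leading term of
$E_\nu$ is
\[
\prod_{a=1}^c\prod_{s=1}^K
\lambda_{a,s}^{\,\nu_{a,s}+\nu_{a,s+1}+\cdots+\nu_{a,K}} .
\]
This term has coefficient $1$, and it determines $\nu$. Hence the leading term
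of a nonzero $G$ reveals one profile $\nu$ together with $N_\nu$. Subtract
$N_\nu E_\nu$ and repeat. There are at most $(n+1)^{cK}$ profiles, and every
polynomial involved has degree at most $n$ in each of the $cK$ indeterminates.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:reduction}}
\label{sect:proof-reduction}

We give the algorithm first and verify its key identity afterwards. The
algorithm treats each admissible pair $\pi=(J,(r_v))$ separately. Let $T_\pi$
be the set of tuples in $\myF^t$ with pattern $\pi$, put
$\rho=dt-\sum_{v\in J}r_v$, and define
\begin{equation}
\label{eq:G}
G_\pi=\sum_{X\in T_\pi}\ \prod_{a=1}^c\ \prod_{v\in U_a\setminus J}
e_{a,\deg_X(v)} .
\end{equation}
This polynomial is homogeneous of degree $\rho$ and has degree at most $n$ in
each indeterminate. There are three stages.

\emph{$1$.~Build the hypergraphs.}
For each array $\tau=(\tau_{a,s})$ with entries in $\{0,1,\ldots,n\}$ and sum
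$\rho$, construct a hypergraph $\myG_{\pi,\tau}$. Its vertex set is the
disjoint union of
\begin{itemize}
\item
$r_v$ \emph{copies} of each $v\in J$, and $K$ copies of each $v\notin J$;
\item
a set $F_{v,s}$ of $d-1$ vertices, called a \emph{filler}, for each $v\notin J$
and $1\leq s\leq K$; and
\item
a set $Q_{a,s}$ of $\tau_{a,s}$ vertices, called a \emph{pool}, for each
$1\leq a\leq c$ and $1\leq s\leq K$.
\end{itemize}
Its edges are
\begin{itemize}
\item
the \emph{lifts}, which are the sets obtained from a member $Y\in\myF$ by
choosing one copy of each element of $Y$; and
\item
the sets $F_{v,s}\cup\{u\}$, where $v\in U_a\setminus J$ and $u$ is either a
copy of $v$ or a vertex of $Q_{a,s}$.
\end{itemize}
The hypergraph is $d$-uniform and has $dK(n-|J|)+dt$ vertices. Under the
bipartiteness assumption of the theorem, place the copies and the pools of each
class on the side of that class, and place its fillers on the other side. This
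shows that $\myG_{\pi,\tau}$ is then bipartite. Call the oracle to obtain the
number $M_{\pi,\tau}$ of perfect matchings of $\myG_{\pi,\tau}$.

\emph{$2$.~Recover the profiles.}
Compute all coefficients of $G_\pi$ from the numbers $M_{\pi,\tau}$, using
Lemma~\ref{lem:count} below. Let $N_{\pi,\nu}$ be the number of $X\in T_\pi$ in
which, for all $a$ and $1\leq r\leq K$, exactly $\nu_{a,r}$ elements of $U_a$
have degree $r$. By \eqref{eq:G} we have $G_\pi=\sum_\nu N_{\pi,\nu}E_\nu$.
Compute the numbers $N_{\pi,\nu}$ by Lemma~\ref{lem:symmetric}.

\emph{$3$.~Apply the weights.}
For each $\nu$ with $N_{\pi,\nu}\neq 0$, put
$\nu_{a,0}=|U_a\setminus J|-\sum_{r\geq 1}\nu_{a,r}$. The tuples in $T_\pi$
contribute
\[
\sum_\nu N_{\pi,\nu}\prod_{a=1}^c
\biggl(\ \prod_{v\in U_a\cap J}\varphi_a(r_v)
\prod_{r=0}^K\varphi_a(r)^{\nu_{a,r}}\biggr)
\]
to \eqref{eq:degree-sum}, where factors with exponent zero are omitted. Add
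this to a running total.

Every tuple has exactly one pattern, so the final total is $S$. For each $\pi$
there are at most $(n+1)^{cK}$ oracle calls, and the remaining work is
polynomial. The admissible pairs can be listed in polynomial time per pair.
Lemma~\ref{lem:patterns} therefore gives the bound \eqref{eq:reduction-time}.
What is left is the identity used in stage~2.

\begin{Lem}
\label{lem:count}
For every admissible $\pi$ and every array $\tau$ as in stage~$1$,
\[
t!\,M_{\pi,\tau}=
(K!)^{n-|J|}\cdot\prod_{v\in J}r_v!\cdot\prod_{a,s}\tau_{a,s}!\cdot
[\lambda^\tau]\,G_\pi .
\]
\end{Lem}
\begin{proof}
Consider a perfect matching of $\myG_{\pi,\tau}$. Each filler lies in exactly
one of its edges, and only such edges can cover pool vertices. So $\rho$
fillers are matched into the pools, and the other $K(n-|J|)-\rho$ fillers cover
one copy each. This leaves $\sum_{v\in J}r_v+\rho=dt$ copies, which must be
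covered by exactly $t$ lifts. The left-hand side of the identity thus counts
the perfect matchings together with an ordering of their lifts.

Replace each copy in the ordered lifts by its original element. The result is a
tuple $X\in\myF^t$. The elements of $J$ have no fillers, so $\deg_X(v)=r_v$ for
$v\in J$. Every other element has only $K$ copies, so its degree is at most
$K$. Hence $X\in T_\pi$.

Now fix $X\in T_\pi$ and count the ordered perfect matchings that give rise to
it. For $v\notin J$, the $K-\deg_X(v)$ copies of $v$ outside the lifts must be
covered by fillers of $v$. So exactly $\deg_X(v)$ fillers of $v$ go to the
pools. First choose these fillers for every $v\notin J$, in such a way that
exactly $\tau_{a,s}$ fillers go to $Q_{a,s}$. The number of choices is
\begin{equation}
\label{eq:choices}
[\lambda^\tau]\prod_{a=1}^c\prod_{v\in U_a\setminus J}e_{a,\deg_X(v)} .
\end{equation}
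Next match the chosen fillers to the pool vertices, in $\prod_{a,s}\tau_{a,s}!$
ways. For each $v\notin J$, assign its $K$ copies bijectively to its
$\deg_X(v)$ occurrences in $X$ and its $K-\deg_X(v)$ remaining fillers, in $K!$
ways. Finally, for each $v\in J$, assign its copies to its occurrences, in
$r_v!$ ways. These choices determine the ordered matching and are determined by
it. Summing \eqref{eq:choices} over $X\in T_\pi$ gives $[\lambda^\tau]G_\pi$.
\end{proof}

\section{Counting paths}

\subsection{Preliminaries}

We first pass from bipartite matchings to paths. Let $B$ be a bipartite graph
with $M$ perfect matchings. We may assume that its two sides $L$ and $L'$ have
the same size $N\geq 1$.

Form a digraph $D$ as follows. Direct the edges of $B$ from $L$ to $L'$, and add
all arcs from $L'$ to $L$. Add a vertex $v_0$ with arcs to all of $L$, and a
vertex $v_1$ with arcs from all of $L'$. A Hamiltonian path from $v_0$ to $v_1$
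alternates between $L$ and $L'$, so it amounts to a perfect matching of $B$
with an ordering of its edges. Therefore $D$ has $2N+2$ vertices and $N!\,M$
such paths.

For an undirected graph, replace each vertex $v$ of $D$ by a path
$v^-,v^\circ,v^+$, and each arc $uv$ by the edge $u^+v^-$. A Hamiltonian path
from $v_0^-$ to $v_1^+$ uses both edges at every $v^\circ$. These paths thus
correspond bijectively to those in $D$.

For colourings, take the complement of $B$, in which $L$ and $L'$ are cliques.
In a proper colouring with $N$ colours, every colour class is an edge of $B$.
So there are $N!\,M$ such colourings.

Consequently, each hypothesis in Theorem~\ref{thm:paths} implies that
\begin{equation}
\label{eq:oracle}
\begin{gathered}
\text{the perfect matchings of a bipartite graph with $N$ vertices}\\
\text{can be counted in time $O^*(\exp(3\delta N))$.}
\end{gathered}
\end{equation}

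\subsection{Residues from moments}

The following lemma recovers the residues of a list of integers from its
moments. The number of moments depends on the length of the list, and not on
the size of its entries.

\begin{Lem}
\label{lem:residues}
Let $p$ be a fixed prime, and let $s_1,\ldots,s_h$ be nonnegative integers with
$h<p^e$. Given the power sums $\sum_i s_i^t$ for $0\leq t<pe$, the numbers
\[
h_j=\bigl|\{i:s_i\equiv j\pmod p\}\bigr|,\qquad 0\leq j<p,
\]
can be computed in polynomial time.
\end{Lem}
\begin{proof}
Work in the ring $\Lambda=\ZZ[u]/(u^p-1)$, which is a free $\ZZ$-module with
basis $1,u,\ldots,u^{p-1}$. In $\ZZ[u]$ we have $(u-1)^p\equiv u^p-1\pmod p$.
Hence $(u-1)^p\in p\Lambda$, and so $(u-1)^r\in p^e\Lambda$ for all $r\geq pe$.
By the Binomial Theorem,
\[
\sum_{j=0}^{p-1}h_ju^j
=\sum_{i=1}^h\bigl(1+(u-1)\bigr)^{s_i}
\equiv\sum_{r<pe}\biggl(\sum_{i=1}^h\binom{s_i}{r}\biggr)(u-1)^r
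\pmod{p^e\Lambda}.
\]
Since $\binom{s}{r}$ is a polynomial of degree $r$ in $s$, each inner sum on the
right is a known rational combination of the given power sums. We thus obtain
every $h_j$ modulo $p^e$. This determines $h_j$, because $0\leq h_j\leq h<p^e$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:paths}}

Fix $p$. All implied constants below depend only on $p$. Put $k=n+m$, and let
$Z$ be the number of inputs on which the circuit evaluates to zero. In
polynomial time we can eliminate the linear gates. Each operand of a
multiplication gate, and also the output, then becomes an affine form in the
inputs and the earlier multiplication gates.

First we replace the circuit by a linear system over $\FF_p$ in Boolean
variables. For each input $i$, introduce a block of variables $\xi_{i,\alpha}$
with $\alpha\in\FF_p$. For each multiplication gate $g$, introduce a block of
variables $\xi_{g,\alpha,\beta}$ with $\alpha,\beta\in\FF_p$. Represent the
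value of $i$ by $\sum_\alpha\alpha\,\xi_{i,\alpha}$ and the value of $g$ by
$\sum_{\alpha,\beta}\alpha\beta\,\xi_{g,\alpha,\beta}$. Require that
\begin{itemize}
\item
the variables of each block sum to $1$;
\item
the sums $\sum_{\alpha,\beta}\alpha\,\xi_{g,\alpha,\beta}$ and
$\sum_{\alpha,\beta}\beta\,\xi_{g,\alpha,\beta}$ equal the first and the second
operand of $g$, respectively; and
\item
the output equals $0$.
\end{itemize}
This system has $n_1\leq p^2k$ variables and at most $3k+1$ equations. In a
Boolean solution, each of the $k$ blocks contains at least one $1$. So a
solution with exactly $k$ ones has exactly one in each block. By induction over
the gates, such a solution records the evaluation of the circuit on a unique
input, and that input is a zero. Conversely, each zero gives exactly one such
solution. Hence there are $Z$ Boolean solutions with $k$ ones.

Next we make all coefficients $0$ or $1$. Number the variables
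$\xi_1,\ldots,\xi_{n_1}$, and write each equation as $a_0+\sum_j a_j\xi_j=0$
with $0\leq a_j<p$. Replace $\xi_j$ by $p$ Boolean variables
$x_{j,1},\ldots,x_{j,p-1},\bar x_j$. Introduce also variables
$o_1,\ldots,o_{p-1}$ whose value is fixed to $1$. In the equations, replace
$a_j\xi_j$ by $x_{j,1}+\cdots+x_{j,a_j}$, and replace $a_0$ by
$o_1+\cdots+o_{a_0}$. For all $j$ and $1\leq b<p$, add the equation
\[
x_{j,b}+\bar x_j+o_1+\cdots+o_{p-1}=0,
\]
which holds if and only if exactly one of $x_{j,b}$ and $\bar x_j$ is $1$. The
new system consists of $m_1=O(k)$ equations $L_i(x)=0$, and each $L_i$ is a sum
of distinct variables.

Let $W$ be the set of assignments to the $pn_1$ Boolean variables in which
exactly $k$ of $x_{1,1},\ldots,x_{n_1,1}$ are $1$. Then
$|W|=\binom{n_1}{k}2^{(p-1)n_1}$, and $W$ contains exactly $Z$ solutions of the
new system.

Now consider, over the integers, the bilinear form
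\[
P(x,y)=\sum_{i=1}^{m_1}y_iL_i(x),
\qquad x\in W,\quad y\in\{0,1,\ldots,p-1\}^{m_1}.
\]
If $x$ solves the system, then $P(x,y)\equiv 0\pmod p$ for all $p^{m_1}$ values
of $y$. Otherwise $y\mapsto P(x,y)\bmod p$ is a nonzero linear form over
$\FF_p$, which has $p^{m_1-1}$ zeros. The number of pairs $(x,y)$ with
$P(x,y)\equiv 0\pmod p$ is therefore
\begin{equation}
\label{eq:zeros}
h_0=p^{m_1-1}|W|+\bigl(p^{m_1}-p^{m_1-1}\bigr)Z .
\end{equation}
There are fewer than $p^e$ pairs in all, where $e=pn_1+m_1+1=O(k)$, and $P$ is
nonnegative on them. By \eqref{eq:zeros} and Lemma~\ref{lem:residues}, we can
compute $Z$ in polynomial time from the moments
\begin{equation}
\label{eq:needed}
\sum_{x\in W}\sum_y P(x,y)^t,\qquad 0\leq t<pe .
\end{equation}

These moments are coefficients of degree sums. Let $U$ be the set of all
variables of $P$. Then $P=P_\myF$ for a bipartite graph $\myF$, which has the
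variables $y_i$ on one side and all other variables on the other. Take
$R=\ZZ[z]$ and the following four classes:
\begin{itemize}
\item
the variables $x_{j,1}$, ranging over $\{0,1\}$ with weights $w(0)=1$ and
$w(1)=z$;
\item
the other Boolean variables, ranging over $\{0,1\}$;
\item
the variables $o_b$, ranging over $\{1\}$; and
\item
the variables $y_i$, ranging over $\{0,1,\ldots,p-1\}$.
\end{itemize}
All weights in the last three classes are $1$. By \eqref{eq:moment}, the $t$th
moment in \eqref{eq:needed} is the coefficient of $z^k$ in the corresponding
degree sum. We evaluate this sum by Theorem~\ref{thm:reduction}, and answer the
oracle calls by \eqref{eq:oracle}.

Finally we bound the running time. All elements of $\ZZ[z]$ that arise have
degree and bit length polynomial in $k$, so each ring operation takes polynomial
time. There is a constant $\gamma$, depending only on $p$, such that
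$|U|+2t\leq\gamma k$ for every $t<pe$. Every oracle call is therefore on a
bipartite graph with at most $2K\gamma k$ vertices, and the total time is
\[
O^*\Bigl(\exp\bigl(\gamma\,(H(2/K)+6\delta K)\cdot k\bigr)\Bigr).
\]
Choose $K=\bigl\lceil\sqrt{\delta^{-1}\log(1/\delta)}\,\bigr\rceil$, which is at
least $4$. Since $H(2/K)=O(K^{-1}\log K)$, both $H(2/K)$ and $\delta K$ are
$O\bigl(\sqrt{\delta\log(1/\delta)}\bigr)$. This gives \eqref{eq:paths-time}.
\qed

\subsection{Proof of Theorem~\ref{thm:equivalence}}

We begin with an observation. Statement~(i) makes every degree sum with a
bounded number of classes and with $t=O(n)$ subexponential, provided that the
ring operations take polynomial time. Indeed, in Theorem~\ref{thm:reduction}
first choose $K$ so that $H(2/K)$ is small, and then choose an algorithm for the
oracle whose exponent is small compared with $1/K$. In the same way, (i) for
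bipartite graphs makes the bipartite degree sums subexponential.

\emph{The equivalence.}
To derive (ii) from (i), apply \eqref{eq:moment} with one class,
$\Omega=\{0,1\}$, $w(0)=1$, and $w(1)=z$, and take the coefficient of $z^k$.

Conversely, assume (ii). If $d$ does not divide $n$, there is no perfect
matching. Otherwise put $t=n/d$. By inclusion--exclusion,
\[
\sum_{x\in\{0,1\}^U}(-1)^{n-|x|}P_\myF(x)^t
\]
counts the tuples in $\myF^t$ whose union is $U$. These tuples are exactly the
ordered perfect matchings, so (i) follows on dividing by $t!$.

\emph{Polynomial systems.}
Let the equations be $q_1(x)=\cdots=q_m(x)=0$. Write each $q_i$ as a sum of
distinct multilinear monomials, and read it as a polynomial over $\ZZ$. Put
$P(x,y)=\sum_i y_iq_i(x)$ with $y\in\{0,1\}^m$. Pad each monomial of $P$ to
degree exactly $d$ with an initial segment of new variables
$o_1,\ldots,o_{d-1}$, whose value is fixed to $1$. Then $P=P_\myF$ for a family
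$\myF$ of $d$-subsets of an $(n+m+d-1)$-element set.

By \eqref{eq:moment} and the observation, we can compute the first $2(n+m+1)$
moments of $P$ in subexponential time. Lemma~\ref{lem:residues} with $p=2$ then
gives the number $h_0$ of pairs $(x,y)$ at which $P$ is even. As in
\eqref{eq:zeros}, we have $h_0=2^{m-1}(2^n+Z)$, where $Z$ is the number of
solutions.

\emph{General graphs from bipartite graphs.}
Let $\Gamma$ be a graph with an even number $n$ of vertices. Define a bipartite
graph $\myF$ with vertices $l_v,b_v$ on one side and $r_v,a_v$ on the other, for
every vertex $v$ of $\Gamma$. Its \emph{main} edges are $l_ur_v$ and $l_vr_u$
for every edge $uv$ of $\Gamma$. Its other edges are $l_va_v$, $a_vb_v$, and
$b_vr_v$ for every $v$. Use one class for each of the four letters. Let
$\varphi(j)$ be the indicator of $j=1$ for the classes $l$, $r$, and $a$, and
the indicator of $j\in\{0,2\}$ for the class $b$.

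Every edge has an end in one of the classes $l$, $r$, $a$. So a tuple of nonzero
weight repeats no edge. At each $v$ there are two cases.
\begin{itemize}
\item
Suppose that $l_v$ is covered by a main edge. Then $a_v$ is covered by
$a_vb_v$, which forces the edge $b_vr_v$. Hence $r_v$ meets no main edge.
\item
Otherwise $l_va_v$ is used and $a_vb_v$ is not. Then $b_vr_v$ cannot be used, so
$r_v$ is covered by a main edge.
\end{itemize}
Thus the main edges form a perfect matching of $\Gamma$ with an orientation of
each edge, and every such oriented matching extends in exactly one way. The
total number of edges used is $n/2+2(n/2)+n/2=2n$. With $t=2n$, the degree sum
is therefore $(2n)!\,2^{n/2}$ times the number of perfect matchings of $\Gamma$.
By the observation, (i) for bipartite graphs implies (i) for $d=2$. The converse
is trivial.

\emph{Sign matrices.}
Let $A'$ be the $0/1$ matrix with entries $(a_{ij}+1)/2$. Then
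\begin{equation}
\label{eq:shift}
y^TAx=2\,y^TA'x-\Bigl(\sum_i y_i\Bigr)\Bigl(\sum_j x_j\Bigr).
\end{equation}
Apply \eqref{eq:moment} to the form $y^TA'x$, with $\Omega=\{-1,1\}$ for both
classes, and with one indeterminate per class marking the entries equal to $1$.
This gives the first $O(n)$ moments of $y^TA'x$ separately for each value of the
pair $(\sum_i y_i,\sum_j x_j)$. By \eqref{eq:shift} and the Binomial Theorem, we
obtain
\[
\mu=\sum_{x,y\in\{\pm1\}^n}(y^TAx)^t
\]
for the least even $t$ such that $4^{n/t}\leq 1+\eta$; note that $t=O(n)$.

Let $V$ be the maximum of $y^TAx$. Replacing $y$ by $-y$ shows that $V$ is also
the maximum of $|y^TAx|$. Hence $V^t\leq\mu\leq 4^nV^t$, and so
$V\leq\mu^{1/t}\leq(1+\eta)V$.
\qed

\end{document}
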